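\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sus}{\mathbf{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Fr}{\mathfrak{A}}
\newcommand{\rest}{{\restriction}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\HOD}{\mathrm{HOD}}

\title{On the Suslin cardinals and the cutpoints of mouse limits}
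\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming $AD^+$, we prove the conjecture of Jackson, Sargsyan and Steel that a cardinal below the height of a mouse limit is a Suslin cardinal exactly when it is a cutpoint of that limit. The main tool is a bound, valid at all Suslin cardinals, on the lengths of the prewellorderings in the associated Martin class.
\end{abstract}

Under determinacy, the important ordinals of descriptive set theory tend to reappear as large cardinals in direct limits of mice. A model example is Woodin's theorem, proved in \cite{Sa}, that $\kappa^1_{2k+3}$ is the least cardinal $\delta$ of $\HOD^{L(\R)}$ which is Woodin in $\mathcal{M}_{2k}(\HOD|\delta)$. Steel's theory of mouse pairs \cite{St1,St2} makes it possible to ask for such a description of all Suslin cardinals at once. Jackson, Sargsyan and Steel \cite{JSS} conjectured that the right description is very simple: among the cardinals of $V$, the Suslin cardinals are those which no extender of the direct limit overlaps.

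This paper proves their conjecture. The method comes from Sargsyan's paper \cite{Sa}, where a direct limit is treated as a prewellordering of the reals and is bounded by studying local copies of it. The exact statement, and its relation to earlier work, are in Section~\ref{sec:main}. Our references are \cite{Mo,J} for descriptive set theory and \cite{St1} for mouse pairs.

\section{On Suslin cardinals}

We work in $ZF+AD^+$, which includes $DC_\R$. The set of reals $\R$ is $\omega^\omega$. A \emph{measure} is a countably complete ultrafilter, and $j_U(\kappa)$ is the order type of the ultrapower of $\kappa$ by the measure $U$, formed with all functions.

$\Sus(\kappa)$ is the class of $\kappa$-Suslin sets, and $\Delta_\kappa$ consists of the sets which are $\kappa$-Suslin and have a $\kappa$-Suslin complement. We call $\kappa$ a \emph{Suslin cardinal} if some $\kappa$-Suslin set is not $\alpha$-Suslin for any $\alpha<\kappa$. The class $\Sus(\kappa)$ is closed under $\exists^\R$, continuous preimages, countable unions and countable intersections. It contains the $\mathbf{\Sigma}^1_2$ sets if $\kappa\geq\omega_1$. If $\kappa<\kappa'$ are Suslin cardinals then $\Sus(\kappa)\subseteq\Delta_{\kappa'}$, by Wadge's lemma.

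From the classification of Suslin cardinals, due to Kechris, Martin, Steel and Jackson, we need the following; see \cite[Sections 2 and 3]{J}.

\begin{theorem}\label{classification}
Let $\kappa<\kappa'$ be consecutive uncountable Suslin cardinals. Then $\Sus(\kappa)$ has a universal set and is closed under unions of length $\kappa$. Moreover:
\begin{enumerate}
\item If $\cf(\kappa)>\omega$ then $\cf(\kappa')=\omega$. There is a map $\phi$ from a set of reals onto $\kappa$ such that for each $\alpha<\kappa$, the sets $\{u:\phi(u)<\alpha\}$ and $\{u:\phi(u)=\alpha\}$ are ${<}\kappa$-Suslin.
\item If $\cf(\kappa)=\omega$ then $\kappa'=\kappa^+$ and $\kappa'$ is regular. The dual of $\Sus(\kappa)$ is $\forall^\R\Gamma$, where $\Gamma$ is an adequate boldface pointclass which is closed under $\exists^\R$ and has the scale property. Disjoint sets in $\Sus(\kappa)$ can be separated by a set in $\Delta_\kappa$. Finally, $\Delta_\kappa$ is closed under unions of length $\kappa$ and contains a prewellordering of $\R$ of length $\kappa$.
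\end{enumerate}
\end{theorem}

Three more standard theorems will be used. By the Kunen--Martin theorem, a $\kappa$-Suslin wellfounded relation has rank less than $\kappa^+$. By a theorem of Kunen, every countably complete filter on an ordinal below $\Theta$ extends to a measure. By the \emph{boldface GCH} of Steel and Woodin (see \cite{St3}), a wellorderable family of subsets of an infinite cardinal $\kappa<\Theta$ has size at most $\kappa$.

\begin{definition}
The \emph{Martin class} $\Lambda_\kappa$ consists of the sets $A\subseteq\R^n$ for which there is a sequence $\la A_\alpha:\alpha<\kappa\ra$ of sets in $\Delta_\kappa$ with the following property: for every countable $\sigma\subseteq\R^n$ there is $\alpha<\kappa$ such that $A\cap\sigma=A_\alpha\cap\sigma$.
\end{definition}

For instance, if $U$ is a measure on $\kappa$ and each $A_\alpha$ is in $\Delta_\kappa$, then the set $\{x:\{\alpha:x\in A_\alpha\}\in U\}$ is in $\Lambda_\kappa$.

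\section{On mouse pairs}

We keep the conventions of \cite{JSS}. Premice are Jensen indexed pfs premice, of either the pure extender or the least branch kind, and \emph{all mouse pairs are projectum stable}. We write $\rho_k(P)$ for the projectum of $P$ at its own degree $k=k(P)$. If $\theta$ is a cardinal of $P$ then $P|\theta$ is the passive initial segment of height $\theta$, taken with degree $0$. Normal trees are $\lambda$-tight. Unless we say otherwise, an \emph{iterate} is countable and is reached without a drop in model or degree. The \emph{mouse limit} $M_\infty(P,\Sigma)$ is the direct limit of the iterates of $(P,\Sigma)$. The maps of the system are $\pi_{R,S}$ and $\pi_{R,\infty}$.

\begin{theorem}[Steel, Siskind--Steel; \cite{St1}, \cite{SS}, {\cite[2.2]{St2}}]\label{basics}
Let $(P,\Sigma)$ be a mouse pair.
\begin{enumerate}
\item Each iterate $R$ of $P$ is the last model of a unique normal tree $\T_{P,R}$ by $\Sigma$, and $\pi_{P,R}$ does not depend on how $R$ was reached. Countably many iterates have a common iterate.
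\item If $Q$ is an initial segment of a possibly dropping iterate of $P$, then the strategy $\Sigma_Q$ induced on $Q$ depends only on $Q$.
\item Mouse pairs of the same kind and degree have the same mouse limit if and only if they have a common iterate. The mouse order wellorders the resulting equivalence classes.
\end{enumerate}
\end{theorem}

For a normal tree $\T$, let $\delta(\T)$ be the supremum of the lengths of the extenders used in $\T$. If $\T$ has limit length then $M(\T)$ is its common part model, taken with degree $0$. Let $\T^{\leq\theta}$ be the longest initial segment of $\T$ which uses only extenders of length at most $\theta$. We record two familiar facts.

\begin{description}
\item[Agreement.] A normal tree by $\Sigma$ is the tree obtained by comparing $P$ with its last model. So if the last models of two such trees $\T$ and $\T'$ agree below $\theta$, and $\theta$ is a cardinal in both, then $\T^{\leq\theta}=\T'^{\leq\theta}$.
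\item[Lifting.] Suppose $\theta\leq\rho_k(R)$, and $\theta$ is a cardinal of $R$ or the height of a passive $R$. A normal tree $\W$ on $R|\theta$ can be read as a tree on $R$ with the same extenders and tree order. The nondropping models of $\W$ are those of the new tree, cut at the supremum of the pointwise image of $\theta$, and the embeddings agree. By internal lift consistency, $\W$ is by $\Sigma_{R|\theta}$ if and only if the new tree is by $\Sigma_R$.
\end{description}

\subsection{Normalization}

Let $\T$ be a normal tree on $P$ with last model $R$, and let $\V$ be a normal tree on $R$. The \emph{full normalization} $X(\T,\V)$ is built by a recursion along $\V$ which consults no strategy. Its extenders are those of $\V$ together with images of those of $\T$. The image of $E^\T_\alpha$ is the top extender of an iterated $0$-ultrapower of the level at which $E^\T_\alpha$ is indexed. The relation ``$X(\T,\V)$ is defined and equals $\Y$'' is $\Sigma^1_2$ in the codes.

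\begin{theorem}\label{normalization}
Let $\T$ and $\V$ be as above.
\begin{enumerate}
\item If $\la\T,\V\ra$ is by $\Sigma$, then $X(\T,\V)$ is defined, is by $\Sigma$, and has the same last model as $\V$.
\item Suppose $X(\T,\V)$ is defined and $\gamma<\lh(\V)$ is a limit ordinal. There is a normal tree $\Y$ of limit length, depending only on $\T$ and $\V\rest\gamma$, such that $\delta(\Y)=\delta(\V\rest\gamma)$ and $X(\T,\V)$ extends $\Y$ by a cofinal branch $c$. The branch $[0,\gamma)_\V$ is determined by $\T$, $\V\rest\gamma$ and $c$. Here the last model of $\V$ may be illfounded.
\end{enumerate}
\end{theorem}

Clause 1 is the main theorem of \cite{SS}. Clause 2 is the combinatorial correspondence between branches; see \cite[Remark 10.8]{Sch}, and \cite[Chapter 6]{St1} for embedding normalization.

We also need $X(\T,\V)$ when $\T$ has limit length and $\V$ is on $M(\T)$. The same recursion applies, because the image of $E^\T_\alpha$ depends only on $\T\rest(\alpha+2)$ and $\V$. If the main branch of $\V$ does not drop, the result has limit length and its common part model is the last model of $\V$. It is an initial segment of $X(\T^\frown b,\V)$ whenever $b$ is a wellfounded cofinal branch of $\T$ and $\V$ is lifted to $M^\T_b$.

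To treat the two cases together, let $R_\T$ be the last model of $\T$ if there is one, and $M(\T)$ otherwise. The next lemma says that the correctness of $\V$ can be checked on a bounded part of $X(\T,\V)$. In particular, one need not know the last branch of $\T$.

\begin{lemma}\label{certificate}
Let $\T$ be a countable normal tree on $P$ by $\Sigma$. Let $\V$ be a countable normal tree on $R_\T$ with last model $S$ and no drop on its main branch. Suppose $\theta<o(S)$ and $\V$ uses only extenders of length at most $\theta$. If $X(\T,\V)$ is defined and $X(\T,\V)^{\leq\theta}$ is by $\Sigma$, then $\V$ is by $\Sigma_{R_\T}$.
\end{lemma}

\begin{proof}
Let $\T^+$ be $\T$ if $\T$ has a last model, and $\T^\frown\Sigma(\T)$ otherwise. Suppose $\gamma<\lh(\V)$ is a limit and $\V\rest\gamma$ is by $\Sigma_{R_\T}$. Lift $\V\rest\gamma$ to the last model of $\T^+$, and let $\Y$ be as in Theorem~\ref{normalization}(2). Put $b=[0,\gamma)_\V$ and $b'=\Sigma_{R_\T}(\V\rest\gamma)$.

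Since $\delta(\Y)\leq\theta<o(S)$, the branch of $\Y$ corresponding to $b$ is already chosen in $X(\T,\V)^{\leq\theta}$. So it is $\Sigma(\Y)$. By Theorem~\ref{normalization}(1), applied to $\T^+$ and $(\V\rest\gamma)^\frown b'$, the branch corresponding to $b'$ is also $\Sigma(\Y)$. Hence $b=b'$.
\end{proof}

\subsection{Cutpoints}

An ordinal $\eta$ is a \emph{cutpoint} of $M$ if no extender $E$ on the $M$-sequence satisfies $\crit(E)<\eta<\lh(E)$. Let $o(\mu)^M$ be the strict supremum of the indices of the extenders with critical point $\mu$. If $\mu$ is a cutpoint then so is $o(\mu)^M$, by coherence \cite[Section 1]{JSS}.

Suppose $\beta<\rho_k(P)$ is a cutpoint of $P$ and the critical point of a total extender on the $P$-sequence. We say $P$ has a \emph{top block beginning at $\beta$} if $o(\beta)^P$ is above every $\nu<\rho_k(P)$ which is the critical point of such an extender.

\begin{theorem}[Steel, {\cite[2.19 and 2.27]{St2}}]\label{steel}
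Let $(P,\Sigma)$ be a mouse pair.
\begin{enumerate}
\item The set of trees $\T_{P,R}$, for $R$ an iterate of $P$, is $|o(M_\infty(P,\Sigma))|$-Suslin in the codes.
\item Suppose $P$ has a top block beginning at $\beta$, and $\mu=\pi_{P,\infty}(\beta)$. Then $|\mu|$ is a Suslin cardinal. There is a $|\mu|$-Suslin set $L$ of normal trees by $\Sigma$ which contains $\T_{P,R}\rest(\alpha+1)$ whenever $R$ is an iterate of $P$ and $\delta(\T_{P,R}\rest(\alpha+1))<\pi_{P,R}(\beta)$.
\end{enumerate}
\end{theorem}

In clause 2 one can take $L$ to be the set of short trees by $\Sigma$.

\begin{theorem}[Jackson--Sargsyan--Steel]\label{jss}
Let $M_\infty$ be a mouse limit.
\begin{enumerate}
\item If $\kappa<o(M_\infty)$ is a cardinal of $V$ and a cutpoint of $M_\infty$, then $\kappa$ is a Suslin cardinal.
\item Suppose $\mu<\rho_k(M_\infty)$ is a cutpoint and the critical point of a total extender of $M_\infty$. Then there is a mouse pair $(Q,\Psi)$ whose limit is an initial segment of $M_\infty$ containing all extenders with critical point $\mu$, and such that $Q$ has a top block beginning at the preimage of $\mu$.
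\item If $\kappa<o(M_\infty)$ is uncountable and regular in $V$, then $\kappa<\rho_k(M_\infty)$ and $\kappa$ is the critical point of a total extender of $M_\infty$.
\end{enumerate}
\end{theorem}

Clause 1 is \cite[Lemma 1.1]{JSS}. Clause 2 is shown in its proof, using \cite[Lemma 4.1]{JSS}. Clause 3 follows from \cite[Lemma 1.6]{JSS}.

\section{The main theorem}\label{sec:main}

The conjecture appears in \cite{St4} and \cite{JSS}. It asserts the converse of Theorem~\ref{jss}(1). In \cite{JSS} the converse is obtained for limits of Suslin cardinals, for the first Suslin cardinal after such a limit, and for the ordinals $\delta^1_{2n+1}$ and their predecessors. The last case rests on Jackson's computation of the projective ordinals. The remaining levels of the projective-like hierarchies were left open, for lack of a bound on ultrapowers at those levels. Blue and Sargsyan \cite[Theorem 5.1]{BS} proved a relativized statement for regular Suslin cardinals: they are cutpoints in the limits of suitable pairs built over a real $x$, for a cone of $x$. We treat every Suslin cardinal and every mouse limit.

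\begin{theorem}[Main Theorem]\label{main}
Assume $AD^+$. Let $(P,\Sigma)$ be a projectum stable mouse pair, and let $\kappa<o(M_\infty(P,\Sigma))$ be an infinite cardinal of $V$. Then $\kappa$ is a Suslin cardinal if and only if it is a cutpoint of $M_\infty(P,\Sigma)$.
\end{theorem}

As observed in \cite{JSS}, this gives the following by way of Steel's analysis of $\HOD$. Here $HPC$ is Hod Pair Capturing.

\begin{corollary}
Assume $AD^++AD_\R+HPC+V=L(\mathcal{P}(\R))$. The Suslin cardinals are exactly the infinite cardinals below $\Theta$ which are cutpoints of the extender sequence of $\HOD$.
\end{corollary}

The descriptive set theoretic part of the proof is the next theorem. It is the analogue, at an arbitrary Suslin cardinal, of the bounds proved in the projective hierarchy by Hjorth \cite{Hj} and Sargsyan \cite{Sa}. Its second sentence extends \cite[Theorem 1.4]{JSS}, where $\kappa$ is assumed to be a limit of Suslin cardinals.

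\begin{theorem}\label{bound}
Let $\kappa<\kappa'$ be consecutive uncountable Suslin cardinals. Every prewellordering of $\R$ in $\Lambda_\kappa$ has length less than $\kappa'$. If $\cf(\kappa)>\omega$, then $j_U(\kappa)<\kappa'$ for every measure $U$ on $\kappa$.
\end{theorem}

We take two ideas from \cite{Sa}. The first is the argument bounding the height of the direct limit in the proof of Woodin's theorem. If the limit were too tall, a local copy of it would capture a Suslin tree, and would then produce a real which it cannot contain. In Section~\ref{sec:martin} we run this argument for an arbitrary prewellordering, with a game taking the place of the internal directed system. The second is that two iteration maps which agree at an ordinal should agree below it \cite[Lemma 2.2]{Sa}, so that bounded pieces of the system can be identified without its maximal branches. Section~\ref{sec:system} uses this to put the prewellordering given by an overlapping block into the Martin class. The functions defined there are a variant of those Sargsyan introduced in \cite[Section 2]{JSS}.

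\section{The prewellorderings in the Martin class}\label{sec:martin}

In this section we prove Theorem~\ref{bound}.

\subsection{Coding in a local copy}

For a real $z$, let $I_z=\{x:x\leq_Tz\}$. A \emph{frame} is a pair $\Fr=(I,\leq)$, where $I=I_z$ for some $z$ and $\leq$ is a prewellordering of $I$. A \emph{generator} of $\Fr$ is a real $g$ such that $I=I_g$.

Tuples and strategies are coded by reals in the usual recursive way. We consider games on $\omega$ in which each player produces a pair of reals. If $\sigma$ is a strategy for either player, $\sigma[g,e]$ is the second real of the response of $\sigma$ to the play $(g,e)$.

Given a frame, let $\la D_c:c\in I\ra$ be the least family of subsets of $I\times2$ satisfying the following equations. It exists because the equations are positive.
\begin{enumerate}
\item If $c=\la0,e,u,i\ra$ with $i<2$, then $D_c=D_e\cup\{(u,i)\}$.
\item If $c=\la1,\sigma\ra$, then $D_c=\bigcup\{D_{\sigma[g,e]}: g\text{ is a generator and }e\in I\}$.
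\item If $c=\la2,\tau,u\ra$, then $D_c=\bigcup\{D_{\tau[g,\la2,\tau,v\ra]}: g\text{ is a generator and }v<u\}$.
\end{enumerate}
For all other $c$ we have $D_c=\emptyset$. For $w\in I$, let $A(\Fr,w)$ be the set of $u\in I$ such that
\[
(u',1)\in D_{w[g,\la2,w,u\ra]}
\]
for some generator $g$ and some $u'$ of the same rank as $u$.

The proof of the next lemma is Moschovakis' proof of the coding lemma, carried out inside the frame determined by the play.

\begin{lemma}\label{local}
Let $\preceq$ be a prewellordering of $\R$, and let $A$ be a union of $\preceq$-classes. There is a real $w$ such that for all $z\geq_Tw$,
\[
A\cap I_z=A\big((I_z,{\preceq}\rest I_z),w\big).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the characteristic function of $A$. In a frame $(I_z,{\preceq}\rest I_z)$, write $|u|$ for the rank of $u$ and $\rho$ for the length of the prewellordering. Call $c$ \emph{sound} if $i=\chi(u)$ for all $(u,i)\in D_c$. Let $\ell(c)\leq\rho$ be the least ordinal which is not $|u|$ for any $(u,i)\in D_c$.

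Player I plays $(g,c)$ and player II plays $(h,e)$. The play is judged in the frame given by $z=g\oplus c\oplus h\oplus e$. Player II wins if either $c$ is not sound, or else $e$ is sound and
\[
\ell(e)>\ell(c)\quad\text{or}\quad\ell(e)=\rho.
\]
Suppose a strategy belongs to $I_z$, and its opponent plays a generator of $I_z$ together with a member of $I_z$. Then the play is judged in the frame given by $z$.

Suppose $\sigma$ is a winning strategy for I, and work in the frame given by $z=\sigma$. Each $\sigma[g,e]$, with $g$ a generator and $e\in I_z$, is sound. So $e_0=\la1,\sigma\ra$ is sound, and $\ell(\sigma[g,e])\leq\ell(e_0)$ for all such $g,e$. If $\ell(e_0)=\rho$, then II defeats $\sigma$ by playing $(z,e_0)$. Otherwise pick $u\in I_z$ with $|u|=\ell(e_0)$. Then $e_1=\la0,e_0,u,\chi(u)\ra$ is sound and $\ell(e_1)>\ell(e_0)$, so II defeats $\sigma$ by playing $(z,e_1)$.

Therefore II has a winning strategy $w$. Fix $z\geq_Tw$. We show by induction on $|u|$ that $c_u=\la2,w,u\ra$ is sound and $\ell(c_u)\geq|u|$. If this holds for $v$, then for every generator $g$,
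\[
w[g,c_v]\text{ is sound and }\ell(w[g,c_v])>|v|,\tag{$*$}
\]
because $w$ wins. By equation 3, the truth of $(*)$ for all $v\prec u$ in $I_z$ gives the claim for $u$. Thus $(*)$ holds for all $v\in I_z$, and the lemma follows.
\end{proof}

\subsection{Uncountable cofinality}

In this subsection $\kappa<\kappa'$ are consecutive Suslin cardinals and $\cf(\kappa)>\omega$.

\begin{lemma}\label{uncountable}
Every prewellordering of $\R$ in $\Lambda_\kappa$ has length less than $\kappa'$.
\end{lemma}

\begin{proof}
Suppose $\preceq$ has length at least $\kappa'$, and $\la A_\alpha:\alpha<\kappa\ra$ witnesses that it is in $\Lambda_\kappa$.

Regard each real as coding a triple $(s,t,\la u_0,\dots,u_{n-1}\ra)$ with $s,t\in\omega^n$. Given a prewellordering $\leq$, let $\leq^*$ compare codes first by the position of $(s,t)$ in a fixed enumeration, and then lexicographically using $\leq$. For a frame $\Fr=(I,\leq)$ and $w\in I$, put
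\[
Z(\Fr,w)=\{(s,t,\la|u_i|_\leq:i<n\ra):\text{a code of }(s,t,\vec u)\text{ is in }A((I,\leq^*),w)\}.
\]
Suppose this is a tree and has a branch with first coordinate $w$. Let $(w,y,h)$ be the leftmost such branch, and set $\Phi(\Fr,w)=y$. Otherwise $\Phi(\Fr,w)$ is undefined.

Let $E(w,y,z)$ hold if for some $\alpha<\kappa$,
\[
(I_z,A_\alpha\rest I_z)\text{ is a frame and }\Phi((I_z,A_\alpha\rest I_z),w)=y.\tag{$\dagger$}
\]
This depends only on the Turing degree of $z$. The construction of $\Phi$ is absolute to countable transitive models of enough set theory, so its graph is $\Sigma^1_2$ in the codes. The statement that a real codes $A_\alpha\rest I_z$ is in $\Delta_\kappa$. So $(\dagger)$ defines a set in $\Sus(\kappa)$ for each $\alpha$, and hence $E\in\Sus(\kappa)$.

Let $C(w)$ be the set of $y$ such that $E(w,y,z)$ holds for a cone of $z$. For $y\in C(w)$, let $\alpha_y(z)$ be the least $\alpha$ satisfying $(\dagger)$. If $y\neq y'$ then $\alpha_y(z)\neq\alpha_{y'}(z)$ wherever both are defined. Comparing these functions on a cone therefore wellorders $C(w)$. It follows that $C(w)$ is countable.

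By Turing determinacy,
\[
y\notin C(w)\iff\exists z_0\,\forall z\geq_Tz_0\ \neg E(w,y,z).
\]
The right side is the projection of a set in the dual of $\Sus(\kappa)$, so it is $\kappa'$-Suslin. Fix a tree $Z$ on $\omega\times\omega\times\kappa'$ projecting to $\{(w,y):y\notin C(w)\}$.

Apply Lemma~\ref{local} to $\preceq^*$ and the set of codes of triples $(s,t,\vec u)$ such that $(s,t,\la|u_i|_\preceq:i<n\ra)\in Z$. Let $w$ be the resulting real. As $C(w)\neq\R$, there is a leftmost branch $(w,y,h)$ of $Z$ with first coordinate $w$.

For a cone of $z\geq_Tw$, the set $\sigma_z=\{|u|_\preceq:u\in I_z\}$ contains the range of $h$. Fix such a $z$, and let $\Fr=(I_z,{\preceq}\rest I_z)$. By the choice of $w$, the tree $Z(\Fr,w)$ is the transitive collapse of the restriction of $Z$ to $\sigma_z$. Hence $\Phi(\Fr,w)=y$. Since ${\preceq}\rest I_z=A_\alpha\rest I_z$ for some $\alpha$, we get $E(w,y,z)$. Thus $y\in C(w)$, although $(w,y)\in p[Z]$. This is a contradiction.
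\end{proof}

\begin{lemma}\label{ultrapower}
If $U$ is a measure on $\kappa$ then $j_U(\kappa)<\kappa'$.
\end{lemma}

\begin{proof}
Let $\phi$ be as in Theorem~\ref{classification}(1). Let $G\subseteq\R^3$ be universal for the $\kappa$-Suslin subsets of $\R^2$, and fix a tree on $\kappa$ projecting to $G$. For $\xi<\kappa$, let $G^\xi$ be the projection of the restriction of this tree to $\xi$. The sets $G^\xi$ are ${<}\kappa$-Suslin and increase to $G$.

Let $f_x(\alpha)$ be the least $\beta$ such that $(x,u,v)\in G$ for some $u,v$ with $\phi(u)=\alpha$ and $\phi(v)=\beta$, and let it be $0$ if there is none. Define $f^\xi_x(\alpha)$ in the same way, using $G^\xi$ and allowing only $\beta<\xi$. Every $f:\kappa\to\kappa$ is some $f_x$, because $\{(u,v):f(\phi(u))=\phi(v)\}$ is a union of $\kappa$ many sets in $\Sus(\kappa)$. So the relation
\[
x\preceq y\iff\{\alpha:f_x(\alpha)\leq f_y(\alpha)\}\in U
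\]
is a prewellordering of length $j_U(\kappa)$.

Each set $\{x:f^\xi_x(\alpha)=\beta\}$ is a finite Boolean combination of ${<}\kappa$-Suslin sets, so it is in $\Delta_\kappa$. By closure under unions of length $\kappa$, the set $A_{\alpha,\xi}=\{(x,y):f^\xi_x(\alpha)\leq f^\xi_y(\alpha)\}$ and its complement are in $\Sus(\kappa)$.

Let $\sigma\subseteq\R$ be countable. By countable completeness there is $\alpha$ such that, for $x,y\in\sigma$, we have $x\preceq y$ if and only if $f_x(\alpha)\leq f_y(\alpha)$. Since $\cf(\kappa)>\omega$, there is $\xi$ such that $f^\xi_x(\alpha)=f_x(\alpha)$ for all $x\in\sigma$. Then $\preceq$ and $A_{\alpha,\xi}$ agree on $\sigma^2$. So $\preceq$ is in $\Lambda_\kappa$, and Lemma~\ref{uncountable} applies.
\end{proof}

\subsection{Countable cofinality}

In this subsection $\kappa$ is an uncountable Suslin cardinal of cofinality $\omega$ which is not the largest Suslin cardinal. The first lemma is a uniform version of Martin's effective perfect set theorem for the odd projective levels, with the same proof.

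\begin{lemma}\label{sections}
Suppose $Y\subseteq\R\times2^\omega$ is in $\Sus(\kappa)$ and every section $Y_x$ is countable. Then there are functions $F_n:\R\to2^\omega$ such that $Y_x\subseteq\{F_n(x):n<\omega\}$ for all $x$, and each set $\{x:F_n(x)(m)=0\}$ is in $\Delta_\kappa$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be as in Theorem~\ref{classification}(2). Choose $C\in\Gamma$ such that $y\in Y_x$ if and only if $(x,y,z)\notin C$ for some $z$. Given $x$, consider the following game. In round $n$, player I plays a finite binary string $s_n$ and an integer $z(n)$, and II replies with a bit $i_n$. Let $y=s_0{}^\frown i_0{}^\frown s_1{}^\frown i_1\cdots$. Player II wins if $(x,y,z)\in C$.

A winning strategy for I would give a perfect subset of $Y_x$, so II wins. As $\Gamma$ is closed under $\exists^\R$, applying the game quantifier to $\Gamma$ yields $\forall^\R\Gamma$ \cite[Section 6D]{Mo}. The third periodicity theorem \cite[Section 6E]{Mo} now gives winning strategies $\tau_x$ such that each set $\{x:\tau_x(p)=i\}$ is in $\forall^\R\Gamma$. There are only two possible values of $i$, so these sets are in $\Delta_\kappa$.

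Suppose $(x,y,z)\notin C$. Among the positions with I to move which follow $\tau_x$ and are compatible with $y$ and $z$, there is a maximal one $p$, as otherwise $\tau_x$ would lose a play. Let $r$ be the length of the binary string built in $p$, and let $m$ be the next entry of $z$. By maximality, for all $j\geq r$,
\[
y(j)=1-\tau_x\big(p^\frown\la y\rest[r,j),m\ra\big).
\]
For arbitrary $x,p,m$, this recursion defines a real $F_{p,m}(x)$ extending the string built in $p$. Each of its bits depends on finitely many values of $\tau_x$. The countably many functions $F_{p,m}$ are as required.
\end{proof}

\begin{lemma}\label{countable}
$\Lambda_\kappa=\Delta_\kappa$. Hence every prewellordering of $\R$ in $\Lambda_\kappa$ has length less than $\kappa^+$.
\end{lemma}

\begin{proof}
Suppose $\la A_\alpha:\alpha<\kappa\ra$ witnesses that $A\subseteq\R$ is in $\Lambda_\kappa$, and suppose $A\notin\Delta_\kappa$. Fix an injective pairing function with $\la n,j\ra>j$, and let $x_n(j)=x(\la n,j\ra)$. Let $t_\alpha(x)$ be the characteristic function of $\{n:x_n\in A_\alpha\}$. The set $Y=\{(x,t_\alpha(x)):x\in\R,\ \alpha<\kappa\}$ is in $\Sus(\kappa)$. Its sections are wellorderable, hence countable. Let $\la F_n:n<\omega\ra$ be given by Lemma~\ref{sections}.

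Because $A\notin\Delta_\kappa$, Wadge's lemma gives Lipschitz maps $g_n$ such that
\[
g_n(x)\in A\iff F_n(x)(n)=0.
\]
The value $g_n(x)(j)$ depends only on $x\rest(j+1)$. So we can build $x$ by recursion with $x_n=g_n(x)$ for all $n$. Choose $\alpha$ such that $A$ and $A_\alpha$ agree on $\{x_n:n<\omega\}$, and then $n$ such that $t_\alpha(x)=F_n(x)$. We get
\[
F_n(x)(n)=1\iff x_n\in A\iff F_n(x)(n)=0,
\]
which is absurd. The second statement follows by the Kunen--Martin theorem.
\end{proof}

Lemmas \ref{uncountable}, \ref{ultrapower} and \ref{countable} prove Theorem~\ref{bound}. We need one more lemma, whose proof is the classical argument for invariant separation.

\begin{lemma}\label{separation}
Let $\la B_{\alpha,\beta}:\alpha,\beta<\kappa\ra$ be $\kappa$-Suslin sets of reals such that $B_{\alpha,\beta}\cap B_{\alpha,\beta'}=\emptyset$ whenever $\beta\neq\beta'$. Then there are functions $g_x:\kappa\to\kappa$, for $x\in\R$, such that each set $\{x:g_x(\alpha)=\beta\}$ is in $\Delta_\kappa$ and contains $B_{\alpha,\beta}$.
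\end{lemma}

\begin{proof}
Let $\phi:\R\to\kappa$ be the rank function of a $\Delta_\kappa$ prewellordering of length $\kappa$. Put
\[
B=\{(u,v,x):x\in B_{\phi(u),\phi(v)}\},\qquad
B'=\{(u,v,x):\exists\beta\neq\phi(v)\ (x\in B_{\phi(u),\beta})\}.
\]
These are disjoint sets in $\Sus(\kappa)$. Both are \emph{saturated}, meaning that membership depends only on $\phi(u)$, $\phi(v)$ and $x$.

Choose $C_0\in\Delta_\kappa$ containing $B$ and disjoint from $B'$. The saturation of $C_n$ is in $\Sus(\kappa)$ and is disjoint from $B'$, so we can choose $C_{n+1}\in\Delta_\kappa$ containing it and disjoint from $B'$. Then $C=\bigcup_nC_n$ is saturated and is in $\Delta_\kappa$. Let $g_x(\alpha)$ be the least $\beta$ such that $(u,v,x)\in C$ when $\phi(u)=\alpha$ and $\phi(v)=\beta$, and $0$ if there is none. This works because $\Delta_\kappa$ is closed under complements and unions of length $\kappa$.
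\end{proof}

\section{The directed system associated to an overlapped cardinal}\label{sec:system}

\subsection{Iterating an initial segment}

\begin{definition}
Let $(R,\Omega)$ be a mouse pair. A cardinal $\theta$ of $R$ is \emph{steady} if $\theta<o(R)$, $\theta\leq\rho_k(R)$, and $\pi_{R,S}$ is continuous at $\theta$ for every iterate $S$ of $R$.
\end{definition}

If $\theta$ is steady then so is each $\pi_{R,S}(\theta)$. Every successor cardinal $\theta<o(R)$ with $\theta\leq\rho_k(R)$ is steady.

In this subsection we fix $(R,\Omega)$ and a steady $\theta$. For an iterate $S$ of $R$, put
\[
\theta_S=\pi_{R,S}(\theta),\qquad Q_S=S|\theta_S,\qquad H_S=M_\infty(Q_S,\Omega_{Q_S}),
\]
and let $k_S:Q_S\to H_S$ be the direct limit map. Note that $H_S$ is formed using only the extenders of $Q_S$, so it can change as $S$ is iterated.

\begin{lemma}\label{anchor}
Let $S$ be an iterate of $R$ and $\V=\T_{R,S}$. The main branch of $\V^{\leq\theta_S}$ does not drop, and its embedding agrees with $\pi_{R,S}$ on $\theta+1$. Consequently $\pi_{R,S}\rest\theta$ depends only on $Q_S$.
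\end{lemma}

\begin{proof}
Let $\xi$ be the least node on the main branch of $\V$ which either is the last node or satisfies $\crit(i^\V_{\xi,\infty})>i^\V_{0,\xi}(\theta)$. Then $i^\V_{0,\xi}$ agrees with $\pi_{R,S}$ on $\theta+1$.

Suppose $G$ is used in $[0,\xi]_\V$ and is applied to $M^\V_\zeta$. Then $\crit(G)\leq i^\V_{0,\zeta}(\theta)$, and equality would contradict steadiness. Thus $\crit(G)^+\leq i^\V_{0,\zeta}(\theta)$ in $M^\V_\zeta$, and so $\lh(G)\leq\theta_S$. It follows that $\V\rest(\xi+1)$ uses only extenders of length at most $\theta_S$.

If $\xi$ is not the last node, the next extender on the main branch has critical point above $\theta_S$ and below $\lambda(E^\V_\xi)$. So $\lh(E^\V_\xi)>\theta_S$. Hence $\V^{\leq\theta_S}=\V\rest(\xi+1)$. By Agreement, this tree depends only on $Q_S$.
\end{proof}

\begin{lemma}\label{welldefined}
Let $S$ and $S'$ be iterates of $R$.
\begin{enumerate}
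\item Every iterate of $Q_S$ is $Q_N$ for some iterate $N$ of $S$ such that $H_N=H_S$ and $k_S=k_N\circ\pi_{S,N}\rest Q_S$.
\item If $H_S=H_{S'}$ then $k_S\circ\pi_{R,S}\rest\theta=k_{S'}\circ\pi_{R,S'}\rest\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause 1 follows from Lifting and steadiness. For clause 2, the pairs on $Q_S$ and $Q_{S'}$ have a common iterate by Theorem~\ref{basics}(3). By clause 1 we may therefore assume that $Q_S=Q_{S'}$ and $k_S=k_{S'}$. Now apply Lemma~\ref{anchor}.
\end{proof}

\subsection{The ultrapower associated to a counterexample}\label{sec:setup}

Until the end of this section we assume that some Suslin cardinal $\kappa_0<o(M_\infty)$ is not a cutpoint of $M_\infty=M_\infty(P,\Sigma)$.

Let $\mu$ be the largest cutpoint below $\kappa_0$. Since $\mu+1$ is not a cutpoint, $\mu$ is a critical point. Since $o(\mu)$ is a cutpoint, $o(\mu)>\kappa_0$. Thus some extender $F$ of $M_\infty$ has critical point $\mu$ and length greater than $\kappa_0$, and $F$ is total. By soundness, $M_\infty$ has the same cardinality as $\rho_k(M_\infty)$, so $\kappa_0\leq\rho_k(M_\infty)$. By Theorem~\ref{jss}(2), we may assume that $P$ has a top block beginning at the preimage of $\mu$.

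Let $\nu=|\mu|$. It is a Suslin cardinal by Theorem~\ref{steel}(2), and it is uncountable because the preimage of $\mu$ is measurable. Let $\kappa$ be the next Suslin cardinal after $\nu$. Then $\mu<\kappa\leq\kappa_0$. Put
\[
\theta=\begin{cases}\kappa&\text{if }\cf(\nu)>\omega,\\
(\kappa^+)^{M_\infty}&\text{if }\cf(\nu)=\omega.\end{cases}
\]

\begin{lemma}
We have $\theta\leq\rho_k(M_\infty)$, and $F$ can be chosen with $\lh(F)>\theta$.
\end{lemma}

\begin{proof}
Only the case $\cf(\nu)=\omega$ needs an argument. Then $\kappa$ is regular. By Theorem~\ref{jss}(3), $\kappa<\rho_k(M_\infty)$ and $\kappa$ is the critical point of a total extender $D$. So $\theta\leq\rho_k(M_\infty)$ and $\theta<i_D(\kappa)<\lh(D)$.

Suppose $\lh(F)<\theta$. Then $F$ is on the sequence of $\Ult(M_\infty,D)$, with index between $\kappa$ and $i_D(\kappa)$. By reflection, the indices of extenders with critical point $\mu$ are unbounded in $\kappa$. So they are unbounded in $i_D(\kappa)$ in the ultrapower, and by coherence also in $M_\infty$. One of them is above $\theta$.
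\end{proof}

Replacing $P$ by an iterate, we may assume that $\mu$, $\theta$ and $F$ have preimages in $P$. If $\cf(\nu)>\omega$ then $\cf(\theta)=\omega$, and we also arrange that $\ran(\pi_{P,\infty})\cap\theta$ is cofinal in $\theta$. In both cases the preimage of $\theta$ is steady in $P$.

Let $\F$ be the set of iterates of $P$. For $R\in\F$, write $\mu_R$, $\theta_R$ and $F_R$ for the preimages in $R$, and define $Q_R$, $H_R$ and $k_R$ as in the previous subsection. Put
\[
\HH=\{H_R:R\in\F\},\qquad\HH_R=\{H_S:S\text{ is an iterate of }R\}.
\]

\begin{lemma}\label{small}
Every $H\in\HH$ has height at most $\mu$, and $|\HH|\leq\nu$.
\end{lemma}

\begin{proof}
Let $R\in\F$ and $N=\Ult(R,F_R)$. Then $Q_R=N|\theta_R$, and $\theta_R$ is a cardinal of $N$ with $\theta_R\leq\lambda(F_R)=\mu_N$. Every iteration of $Q_R$ lifts to an iteration of $N$ which moves the ordinals below $\theta_R$ in the same way. An induction on ranks in the directed system of $Q_R$ gives $k_R(a)\leq\pi_{N,\infty}(a)<\mu$ for $a<\theta_R$, and likewise for the iterates of $Q_R$. So $o(H_R)\leq\mu$.

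Each member of $\HH$ is therefore canonically coded by a subset of $\mu$. By Theorem~\ref{basics}(3), $\HH$ is wellorderable. The boldface GCH gives $|\HH|\leq\nu$.
\end{proof}

The sets $\HH_R$ generate a countably complete filter on $\HH$. Fix a measure $U$ extending it. For $R\in\F$ and $a<\theta_R$, define $f_{R,a}:\HH_R\to\mu$ by
\[
f_{R,a}(H_S)=k_S(\pi_{R,S}(a)),\qquad S\text{ an iterate of }R.
\]
This is well defined by Lemma~\ref{welldefined}(2).

\begin{lemma}\label{embedding}
The map $\pi_{R,\infty}(a)\mapsto[f_{R,a}]_U$ is a well defined order embedding of $\theta$ into the ultrapower of $\mu$ by $U$.
\end{lemma}

\begin{proof}
Given $(R,a)$ and $(R',a')$, let $N$ be a common iterate of $R$ and $R'$. For every iterate $S$ of $N$,
\[
f_{R,a}(H_S)\leq f_{R',a'}(H_S)\iff\pi_{R,S}(a)\leq\pi_{R',S}(a')\iff\pi_{R,\infty}(a)\leq\pi_{R',\infty}(a').
\]
Since $\HH_N\in U$, the lemma follows.
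\end{proof}

\subsection{Coding the functions}

In this subsection we assume $\cf(\nu)=\omega$, so that $\theta$ is a successor cardinal of $M_\infty$. We show that enough of the functions $f_{R,a}$ have $\nu$-Suslin codes. The obstacle is that $\F$ need not be $\nu$-Suslin, because $\T_{P,R}$ may end with a maximal branch. We get around this by leaving that branch out of the code.

Let $L$ be as in Theorem~\ref{steel}(2). For $R\in\F$, write $\T_R=\T_{P,R}$ and $\tau_R=o(\mu_R)^R$. Thus $\theta_R<\tau_R$. We use the convention that an iteration map sends the height of its domain to the height of its target.

Suppose $G$ is used on the main branch of $\T_{R,S}$ and is applied to $N$. Then $\crit(G)$ is measurable in $N$. As $N$ has a top block and $\tau_N$ is a cutpoint, $(\crit(G)^+)^N<\tau_N$, and so $\lh(G)<\tau_S$. Hence all extenders used in $\T_{R,S}$ have length less than $\tau_S$. In particular $\delta(\T_R)\leq\tau_R$. If equality holds, then the last node of $\T_R$ is a limit ordinal.

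\begin{lemma}\label{short}
If $R\in\F$, $\T=\T_R\rest(\alpha+1)$ and $\delta(\T)<\tau_R$, then $\T\in L$.
\end{lemma}

\begin{proof}
Choose a total extender $G$ of $R$ with critical point $\mu_R$ and $\lh(G)>\delta(\T)$. Let $N=\Ult(R,G)$ and $N'=\Ult(N,F_N)$. As $\delta(\T)$ is a cardinal of $R$, we have $\delta(\T)\leq\mu_N<\mu_{N'}$. The models $R$ and $N'$ agree past $\delta(\T)$. By Agreement, $\T$ is an initial segment of $\T_{N'}$, and Theorem~\ref{steel}(2) applies.
\end{proof}

\begin{definition}
A \emph{code} is a triple $(\T,\eta,a)$ with the following properties.
\begin{enumerate}
\item $\T$ is a countable normal tree on $P$. Either $\T\in L$ has a last model and no drop on its main branch, or $\T$ has limit length and $\T\rest(\alpha+1)\in L$ for all $\alpha<\lh(\T)$.
\item $\eta<o(R_\T)$ is a successor cardinal of $R_\T$, $\eta\leq\rho_k(R_\T)$, and $a<\eta$.
\end{enumerate}
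For $H\in\HH$ and $b<\mu$, let $B_{H,b}$ be the set of codes $(\T,\eta,a)$ for which there is an iterate $S$ of $(R_\T,\Sigma_{R_\T})$ such that $S|\pi_{R_\T,S}(\eta)$ has mouse limit $H$, and the map into this limit sends $\pi_{R_\T,S}(a)$ to $b$.
\end{definition}

We identify these objects with the reals coding them. The set of codes is $\nu$-Suslin. For any code, $\T$ is by $\Sigma$, so $(R_\T,\Sigma_{R_\T})$ is a mouse pair, and $\eta$ is steady in it. By Lemma~\ref{welldefined}(2) applied to this pair,
\[
B_{H,b}\cap B_{H,b'}=\emptyset\quad\text{whenever }b\neq b'.
\]

\begin{lemma}\label{suslin}
Each $B_{H,b}$ is $\nu$-Suslin.
\end{lemma}

\begin{proof}
We may assume $b<o(H)$. By Lemma~\ref{welldefined}(1), fix $N\in\F$ and $\bar b$ such that $H_N=H$ and $k_N(\bar b)=b$. We claim that a code $(\T,\eta,a)$ is in $B_{H,b}$ if and only if there are countable normal trees $\V$ on $R_\T$ and $\W$ on $Q_N$, with last models and no drops on their main branches, such that the following hold. Here $S$ is the last model of $\V$ and $\eta^*=i^\V(\eta)$.
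\begin{enumerate}
\item[(i)] $\W$ is by $\Sigma_{Q_N}$, its last model is $S|\eta^*$, and $i^\W(\bar b)=i^\V(a)$.
\item[(ii)] $\V$ uses only extenders of length at most $\eta^*$, the tree $X(\T,\V)$ is defined, and $X(\T,\V)^{\leq\eta^*}\in L$.
\end{enumerate}
This suffices. Indeed, (i) is $\nu$-Suslin by Theorem~\ref{steel}(1) and Lemma~\ref{small}, and (ii) is $\nu$-Suslin because $L$ is.

Suppose (i) and (ii) hold. By Lemma~\ref{certificate}, $\V$ is by $\Sigma_{R_\T}$, so $S$ is an iterate of $R_\T$. By Theorem~\ref{basics}(2), the strategies induced on $S|\eta^*$ by $\V$ and by $\W$ coincide. So $S|\eta^*$ has mouse limit $H$, and $i^\V(a)$ is sent to $k_N(\bar b)=b$.

Conversely, let $S$ witness that $(\T,\eta,a)\in B_{H,b}$, and let $\eta^*=\pi_{R_\T,S}(\eta)$. The pairs on $S|\eta^*$ and $Q_N$ have a common iterate. By Lemma~\ref{welldefined}(1), we may assume that $S|\eta^*$ is itself an iterate of $Q_N$, via a normal tree $\W$. Both $i^\W(\bar b)$ and $\pi_{R_\T,S}(a)$ are sent to $b$, so they are equal. Let $\V=(\T_{R_\T,S})^{\leq\eta^*}$. By Lemma~\ref{anchor}, the main branch of $\V$ does not drop and (i) holds.

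For (ii), use Lemma~\ref{welldefined}(1) again to find $N'\in\F$ with $Q_{N'}=S|\eta^*$. The tree $X(\T,\V)$ is defined and is by $\Sigma$, by Theorem~\ref{normalization}(1) and the remarks after it. Agreement gives
\[
X(\T,\V)^{\leq\eta^*}=(\T_{N'})^{\leq\theta_{N'}}.
\]
This tree is in $L$ by Lemma~\ref{short}, since $\theta_{N'}<\tau_{N'}$.
\end{proof}

\begin{lemma}\label{enough}
Every $\xi<\theta$ can be written as $\pi_{R,\infty}(a)$ in such a way that some code belongs to $B_{H,f_{R,a}(H)}$ for all $H\in\HH_R$.
\end{lemma}

\begin{proof}
Choose $R\in\F$ and $a$ with $\pi_{R,\infty}(a)=\xi$. There are three cases.

\emph{Case 1: $\delta(\T_R)<\tau_R$.} By Lemma~\ref{short}, $(\T_R,\theta_R,a)$ is a code. It clearly has the required property.

\emph{Case 2: $\delta(\T_R)=\tau_R$, and $\pi_{R,S}$ is continuous at $\tau_R$ for every iterate $S$ of $R$.} Let $\T$ be $\T_R$ without its last node. Then $\T$ has limit length and $R_\T=R|\tau_R$. By Lemma~\ref{short}, $(\T,\theta_R,a)$ is a code.

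Let $S$ be an iterate of $R$. Since $\tau_R$ is a cutpoint and $R$ has a top block, $\T_{R,S}$ is based on $R|\tau_R$. By continuity, it is the lift of a tree on $R|\tau_R$ with last model $S|\tau_S$. So $S|\tau_S$ is an iterate of $R_\T$, and it witnesses that the code is in $B_{H_S,f_{R,a}(H_S)}$.

\emph{Case 3: $\delta(\T_R)=\tau_R$, and some $\pi_{R,S}$ is discontinuous at $\tau_R$.} Let $R'$ be the first model on the main branch of $\V=\T_{R,S}$ such that $\pi_{R,R'}$ is discontinuous at $\tau_R$. It has a successor index $\gamma+1$. Put
\[
\zeta=\max\big(\sup\pi_{R,R'}[\tau_R],\ \lambda(E^\V_\gamma)\big).
\]
Then $\zeta<\tau_{R'}$. The model $R$ is generated by $\ran(\pi_{P,R})\cup\tau_R$, and $R'$ is generated by $\ran(\pi_{R,R'})\cup\lambda(E^\V_\gamma)$. So $R'$ is generated by $\ran(\pi_{P,R'})\cup\zeta$.

If $\delta(\T_{R'})=\tau_{R'}$, some tail of the main branch of $\T_{R'}$ would have critical point above $\zeta$. That critical point would not be generated by $\ran(\pi_{P,R'})\cup\zeta$. Hence $\delta(\T_{R'})<\tau_{R'}$, and Case 1 applies to $R'$ and $\pi_{R,R'}(a)$.
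\end{proof}

\subsection{The proof of the main theorem}

One direction of Theorem~\ref{main} is Theorem~\ref{jss}(1). For the other, suppose there is a counterexample, and let $\mu,\nu,\kappa,\theta,\HH$ and $U$ be as in Section~\ref{sec:setup}. By Lemma~\ref{small} we may regard $U$ as a measure on $\nu$.

Suppose first that $\cf(\nu)>\omega$. A bijection between $\mu$ and $\nu$ induces a bijection between their ultrapowers by $U$. So Lemma~\ref{embedding} gives an injection of $\kappa$ into $j_U(\nu)$. But $\kappa$ is a cardinal, and $j_U(\nu)<\kappa$ by Theorem~\ref{bound}. This is a contradiction.

Suppose now that $\cf(\nu)=\omega$, so that $\kappa=\nu^+$. Use Lemma~\ref{suslin} and Lemma~\ref{separation}, after reindexing by $\nu$, to get functions $g_x:\HH\to\mu$ such that each set $\{x:g_x(H)=b\}$ is in $\Delta_\nu$ and contains $B_{H,b}$. For each $H\in\HH$, the set $\{(x,y):g_x(H)\leq g_y(H)\}$ is a union of $\nu$ many sets in $\Delta_\nu$, so it is in $\Delta_\nu$. Therefore the prewellordering
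\[
x\preceq y\iff\{H:g_x(H)\leq g_y(H)\}\in U
\]
is in $\Lambda_\nu$. By Theorem~\ref{bound}, its length is less than $\kappa$.

On the other hand, by Lemma~\ref{enough}, each point in the range of the embedding of Lemma~\ref{embedding} has the form $[g_x]_U$. So the length of $\preceq$ is at least $\theta>\kappa$. This contradiction completes the proof of Theorem~\ref{main}. \qed

\section{Some remarks}

The proof uses no partition property and no analysis of measures. In particular, it gives the projective case of the conjecture without Jackson's computation of the projective ordinals. Lemma~\ref{local} holds under $AD$ for every prewellordering of the reals, whatever its complexity, and may be useful elsewhere.

Jackson, Sargsyan and Steel also ask whether $j_U(\eta)\leq\kappa'$ whenever $\kappa'$ is a Suslin cardinal, $\eta<\kappa'$, and $U$ is a measure on $\eta$. We have not answered this question in full. Theorem~\ref{bound} gives a positive answer when $|\eta|$ is a Suslin cardinal of uncountable cofinality. For other $\eta$, the missing ingredient is a coding of all functions on $\eta$ which is as simple as the one in Lemma~\ref{ultrapower}. The main theorem does not need such a coding, because only the functions $f_{R,a}$ matter there, and iteration trees code them.

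\end{document}
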